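\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{{\bf A}}
\newcommand{\e}{{\bf e}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}^1}
\renewcommand{\Re}{{\rm Re\,}}
\renewcommand{\Im}{{\rm Im\,}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\large Sharp two-term trace bounds for the Dirichlet Laplacian\\ on rough planar domains}
\end{center}

\begin{center}
Claude. Autonomous unpublished manuscript
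\end{center}

\begin{abstract}
We show that the two-term Weyl formula for traces of the Dirichlet Laplacian is an upper bound on every simply connected planar domain of finite area and for every value of the semi-classical parameter, provided that the perimeter is measured at the resolution of a fixed number of wavelengths and its coefficient is lowered by an arbitrarily small amount. The boundary needs no regularity. The test function is monotone but need not be convex, so Riesz means of every positive order are covered. For smooth test functions the domain may also have any number of large holes.

As a consequence, the disc is asymptotically optimal, to second order, for every Riesz mean of positive order. For simply connected planar domains with Dirichlet conditions this proves a conjecture of Frank and Larson. Along the way we bound the number of eigenvalues of a magnetic Laplacian below a Landau level in terms of the flux, for variable fields on simply connected domains.
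\end{abstract}

\tableofcontents

\section{Introduction and the main results}

\subsection{The setting and the semi-classical bounds}

Let $H_\Omega$ be the Dirichlet Laplacian on an open set $\Omega\subset\R^2$ of finite area, and let $N(E,\Omega)$ be the number of its eigenvalues below $E$. If $\Omega$ is smooth and bounded and $f$ is a Schwartz function, then
\begin{equation}\label{eq:weyl}
\Tr f(h^2H_\Omega)=h^{-2}\big(C_0(f)\,|\Omega|-h\,C_1(f)\Per(\Omega)+o(h)\big)\qquad\text{as }h\to0,
\end{equation}
where $\Per$ denotes the perimeter and
$$
C_0(f):=\frac1{4\pi}\int_0^\infty f(E)\,dE,\qquad C_1(f):=\frac1{4\pi}\int_0^\infty f(k^2)\,dk .
$$
Cornean, Fournais, Frank and Helffer \cite{CFFH} proved an expansion of this type in a strong magnetic field. They noted that its second term lowers the eigenvalue count, and asked for which fields and domains the first term is a bound for all $h$. At zero field this is P\'olya's conjecture \cite{Po},
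\begin{equation}\label{eq:polya}
D(E,\Omega):=\frac{E|\Omega|}{4\pi}-N(E,\Omega)\geq0,
\end{equation}
which Tang and Wang \cite{TW} recently proved for simply connected domains.

We ask whether the \emph{second} term in \eqref{eq:weyl} is universal as well. A boundary which is corrugated on the scale $h$ could conceivably be cheaper than a straight one, and no asymptotic formula for a fixed domain would detect this. Our main result says that it cannot happen.

We need three definitions. A \emph{hole} of $\Omega$ is a bounded component of $\R^2\setminus\Omega$. Thus $\Omega$ has no holes exactly when all its components are simply connected. We call $f$ \emph{admissible} if $f(E)=\int_E^\infty g$, where $g:(0,\infty)\to[0,\infty)$ is lower semicontinuous and
$$
\liminf_{E\to0}g(E)>0,\qquad \int_0^\infty(\sqrt E+E)\,g(E)\,dE<\infty .
$$
Examples are $f(E)=(1-E)_+^\gamma$ for any $\gamma>0$, and the Fermi--Dirac distribution. Finally, we fix a radial, non-increasing function $\rho\in C^1(\R^2)$ with integral one which vanishes outside the unit disc. We put $\rho_r(x)=r^{-2}\rho(x/r)$ and define the \emph{perimeter at resolution $r$} by
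$$
\Per_r(\Omega):=\int_{\R^2}|\nabla(1_\Omega*\rho_r)|\,dx .
$$
This quantity tends to $\Per(\Omega)\in[0,\infty]$ as $r\to0$.

\begin{theorem}\label{main}
Let $f$ be admissible and $0<\epsilon<1$. There is an $R>0$ such that, for all $h>0$ and all open sets $\Omega\subset\R^2$ of finite area without holes,
\begin{equation}\label{eq:main}
\Tr f(h^2H_\Omega)\leq h^{-2}\big(C_0(f)\,|\Omega|-(1-\epsilon)\,h\,C_1(f)\Per_{Rh}(\Omega)\big).
\end{equation}
If $f$ is also a Schwartz function on $[0,\infty)$, then \eqref{eq:main} holds for sets with any number of holes, provided each hole has diameter at least $R^2h$.
\end{theorem}

The example of a disc shows that $1-\epsilon$ cannot be replaced by a number larger than one. Some smoothing of the perimeter is necessary too, since a long thin spike makes $\Per(\Omega)$ arbitrarily large at a negligible cost in area.

Because $R$ does not depend on $\Omega$, the theorem applies to domains which vary with $h$.

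\begin{corollary}\label{shape}
Let $f$ be admissible, and let $M(h)$ be the supremum of $\Tr f(h^2H_\Omega)$ over all open sets of area one without holes. Then
\begin{equation}\label{eq:shape}
M(h)=h^{-2}\big(C_0(f)-2\sqrt\pi\,h\,C_1(f)+o(h)\big)\qquad\text{as }h\to0 .
\end{equation}
If $\Omega_h$ are such sets with $\Tr f(h^2H_{\Omega_h})\geq M(h)-o(h^{-1})$, then there are discs $\D_h$ of area one with $|\Omega_h\triangle\D_h|\to0$. If $f$ is also a Schwartz function, both statements remain true when holes of diameter at least $hT(h)$ are allowed, for any given function $T(h)\to\infty$.
\end{corollary}

Let us compare these statements with earlier work. For Riesz means of order $\gamma\geq1$, the first term in \eqref{eq:main} alone gives the inequality of Berezin \cite{Be} and Li and Yau \cite{LY}. Negative corrections of the right order, with non-sharp constants, were found for $\gamma\geq3/2$ in \cite{We,GLW}; see also \cite{KVW} for $\gamma=1$. Frank and Larson \cite{FL1} proved \eqref{eq:weyl} for all $\gamma>0$ on each Lipschitz domain, and gave a uniform version for convex domains. In the same paper they formulate the conjecture that optimizers of Riesz means converge to a ball. This problem goes back to \cite{La}. It has been studied among convex sets in \cite{FL2}, where it is solved in the plane for all $\gamma>0$, and among disjoint unions of convex sets in \cite{FL3}. Corollary \ref{shape} removes convexity in the planar Dirichlet problem, keeps the full range $\gamma>0$, and identifies the second term of the optimal value.

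Our proof passes through a magnetic operator. It yields the following answer to the question raised in \cite{CFFH}, for sets without holes.

\begin{theorem}\label{magnetic}
Let $\Omega\subset\R^2$ be an open set of finite area without holes. Let $\A\in C^\infty(\Omega,\R^2)$ satisfy $B:=\curl\A\geq B_0>0$. Then, for all $h>0$ and $K=1,2,\ldots,$ the Dirichlet realization of $(-ih\nabla-\A)^2$ has at most $\frac K{2\pi h}\int_\Omega B\,dx$ eigenvalues below $(2K+1)B_0h$.
\end{theorem}

For constant fields this was proved on tiling domains by Frank, Loss and Weidl \cite{FLW}, and on the disc by Baur \cite{Ba}.

We should also say what is not proved here. We do not obtain P\'olya's conjecture for sets with arbitrary holes. We obtain no second term for the counting function itself ($\gamma=0$), and none for the magnetic operator. The number $R$ comes from a compactness argument and is not explicit.

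\subsection{The thermodynamic limit}

The operator $h^2H_\Omega$ is unitarily equivalent to $H_{\Omega/h}$, so our results can be read as statements about large containers. The functions
$$
f(E)=\big(e^{\beta(E-\mu)}+1\big)^{-1}\qquad\text{and}\qquad f(E)=\beta^{-1}\ln\big(1+e^{-\beta(E-\mu)}\big)
$$
are admissible Schwartz functions. They give the density and the pressure of a free Fermi gas, the quantities whose surface corrections are computed in \cite{Ku,CFFH}.

\begin{corollary}
Let $f$ be one of these two functions. For $L>0$ let $\Omega_L$ be any open set of area $L^2$ whose holes have diameter at least $T_L$, where $T_L\to\infty$. Then
$$
\frac1{|\Omega_L|}\Tr f(H_{\Omega_L})\leq C_0(f)-2\sqrt\pi\,C_1(f)\,L^{-1}+o(L^{-1})\qquad\text{as }L\to\infty .
$$
Equality forces $L^{-1}\Omega_L$ to converge in measure to a disc, up to translations.
\end{corollary}

This is Corollary \ref{shape} with $h=L^{-1}$.

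\subsection{Outline of the paper}

We use the unitary boundary transport introduced by Tang and Wang \cite{TW}. The main new idea is to cut the domain by a straight wall and to move this wall. Each wave that hits the wall then makes an eigenvalue of the transport go round the unit circle, and on average this adds $1/2$ to the deficit \eqref{eq:polya}. The total is exactly \emph{twice} the cost of the wall. The surplus must be paid by whatever boundary faces the wall, however rough it is.

\begin{itemize}
\item Section \ref{sec:disc} defines a local density for the deficit and gives a crude lower bound for it.
\item Section \ref{sec:wall} contains the moving wall argument, Proposition \ref{wall}.
\item Section \ref{sec:rough} derives the sharp local bound, Proposition \ref{local}. We use the blow-up method for measures, in the spirit of \cite{FM}.
\item Theorem \ref{main} and Corollary \ref{shape} are proved in Sections \ref{sec:main} and \ref{sec:shape}.
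\item Appendix \ref{app:index} proves Theorem \ref{magnetic} and the refinement of \eqref{eq:polya} that we need. Appendix \ref{app:kernel} contains a standard kernel estimate.
\end{itemize}

\section{Local bounds in a disc}\label{sec:disc}

By scaling we take $h=1$ until Section \ref{sec:shape}. We write $\D(x,r)$ for an open disc, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\omega(t)=(1+t)^{-10}$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. Let $\OO_T$ be the class of open sets of finite area whose holes have diameter at least $T$, and let $\OO_\infty$ be the class of those without holes. If $\Omega\in\OO_T$ and $Q$ is a convex open set of diameter less than $T$, then $\Omega\cap Q\in\OO_\infty$. We put
$$
d(x):=\dist(x,\R^2\setminus\Omega),\qquad Z_\Omega:=\{x:\ 0<d(x)<1\}.
$$
For $f(E)=\int_E^\infty g$ we have $C_1(f)=\frac1{4\pi}\int_0^\infty g(E)\sqrt E\,dE$. The quantity to be bounded from below is
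\begin{equation}\label{eq:deficit}
\E_f(\Omega):=C_0(f)|\Omega|-\Tr f(H_\Omega)=\int_0^\infty g(E)\,D(E,\Omega)\,dE .
\end{equation}

\emph{In Sections \ref{sec:disc}--\ref{sec:rough}, $f$ is a non-increasing Schwartz function on $[0,\infty)$}, and the constants $c,C>0$ depend only on $f$ and $\rho$. By \eqref{eq:polya} (see Corollary \ref{holonomy}) we have $\E_f\geq0$ on $\OO_\infty$. For any open set $\Omega$ we define
$$
s_\Omega(x):=C_0(f)-f(H_\Omega)(x,x)\quad(x\in\Omega),\qquad s_\Omega(x):=0\quad(x\notin\Omega).
$$
Thus $\E_f(\Omega)=\int s_\Omega$ if $|\Omega|<\infty$. By Lemma \ref{kernel},
\begin{equation}\label{eq:locality}
|s_\Omega(x)-s_{\Omega'}(x)|\leq C\omega(t)\qquad\text{if }\ \Omega\cap\D(x,t)=\Omega'\cap\D(x,t).
\end{equation}
Since $s_{\R^2}=0$, this gives $|s_\Omega|\leq C\omega(d)1_\Omega$. For a half-plane, the method of images shows that the density at distance $t$ from the boundary is $s_+(t)=(2\pi)^{-2}\int f(|\xi|^2)\cos(2t\xi_2)\,d\xi$. Hence
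\begin{equation}\label{eq:halfplane}
\int_0^\infty s_+(t)\,dt=C_1(f).
\end{equation}

\begin{proposition}\label{crude}
Let $\Omega\in\OO_T$ and $2r<T$. Let $\chi$ be a Lipschitz, non-increasing function of $|x-y|$ which vanishes outside $\D(y,r)$. Then
$$
\int\chi\,s_\Omega\,dx\geq-C\,\|\nabla\chi\|_\infty\,|\Omega\cap\D(y,r)| .
$$
\end{proposition}

\begin{proof}
For $t\leq r$ we have $\E_f(\Omega\cap\D(y,t))\geq0$. Therefore \eqref{eq:locality} gives
$$
\int_{\D(y,t)}s_\Omega\,dx\geq-C\int_{\Omega\cap\D(y,t)}\omega(t-|x-y|)\,dx .
$$
We multiply by minus the radial derivative of $\chi$ at radius $t$ and integrate over $t$.
\end{proof}

All errors below will be measured by the area of the boundary layer $Z_\Omega$, with the help of the following facts.

\begin{lemma}\label{layer}
Let $\Omega\in\OO_T$.
\begin{enumerate}
\item[(i)] If $d(x)\geq1$, then $Z_\Omega\cap\D(x,d(x))$ contains a disc of radius $1/2$.
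\item[(ii)] If $1\leq d(x)<T/2$, then $|Z_\Omega\cap\D(x,3d(x))|\geq c\,d(x)$.
\item[(iii)] If $1\leq t<T/2$ and $V\subset\R^2$ is measurable, then
$$
|\{x\in V\cap\Omega:\ d(x)\leq t\}|\leq Ct\,|Z_\Omega\cap(V+\D(0,3t))| .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Every point at which $d=1/2$ is the center of a disc of radius $1/2$ contained in $Z_\Omega$. Let $y\notin\Omega$ be a point nearest to $x$. The point of $[y,x]$ at distance $1/2$ from $y$ gives (i).

For (ii), consider the circles around $y$ of integer radius between $1$ and $d(x)$. Each meets $[y,x]$ at a point where $d\geq1$. Each also meets the component of $y$ in $\R^2\setminus\Omega$, whose diameter is at least $T$. So each circle contains a point with $d=1/2$, and the corresponding discs are disjoint.

For (iii), the points with $d<1$ belong to $Z_\Omega$. We cover the others by the discs $\D(x,3d(x))$ and extract a disjoint Vitali subfamily. The area of these points is then at most $C\sum_id(x_i)^2\leq Ct\sum_id(x_i)$, and we apply (ii).
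\end{proof}

\section{Local bounds in front of a flat wall}\label{sec:wall}

By \eqref{eq:halfplane}, a straight wall of length $\ell$ contributes about $C_1(f)\ell$ to $\E_f$. We now show that a set without holes which has such a wall has a deficit of twice this size.

\begin{proposition}\label{wall}
Given $\epsilon>0$, there are $w_0,\ell_0>0$ with the following property. Let $\ell\geq\ell_0$ and $b>w_0$, and let $\Omega\in\OO_\infty$ contain the rectangle $[0,\ell]\times[0,w_0]$. Then, with $Q_w:=(0,\ell)\times(w,b)$,
\begin{equation}\label{eq:wall}
\frac1{w_0}\int_0^{w_0}\E_f(\Omega\cap Q_w)\,dw\geq(2C_1(f)-\epsilon)\,\ell .
\end{equation}
\end{proposition}

Before the proof we describe the tool it relies on. Let $S$ be the shift $S\e_j=\e_{j+1}$ on $\ell^2(\{0,1,\ldots\})$, and let $P_0$ be the projection onto $\e_0$. For $E>0$ we put $J_1=\sqrt E\,\Re S$ and $J_2=-\sqrt E\,\Im S$. These self-adjoint operators satisfy
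\begin{equation}\label{eq:J}
-i[J_1,J_2]=\tfrac E2P_0,\qquad J_1^2+J_2^2=E\big(1-\tfrac12P_0\big).
\end{equation}
The \emph{transport} along a path $\gamma$ is the final value of the solution of $W'=i(\dot\gamma_1J_1+\dot\gamma_2J_2)W$, $W(0)=1$. It is unitary. Let $q$ be a smooth real function on the unit circle which vanishes near $1$ and satisfies
\begin{equation}\label{eq:q}
q(e^{2\pi i\vartheta})^2\leq\vartheta\qquad(0<\vartheta\leq1).
\end{equation}
If $G$ is a Jordan polygon and $U$ is the transport once around $\partial G$ in the positive sense, then Corollary \ref{holonomy} states that
\begin{equation}\label{eq:hol}
D(E,G)\geq\|q(U)\|_2^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{wall}]
We fix $E>0$, $\delta>0$ and $q$ as above. Constants $C_q$ depend only on $q$.

\medskip
\emph{Step 1. The transport as a function of $w$.}
By the Riemann mapping theorem, $\Omega$ is an increasing union of finite disjoint unions of Jordan polygons, which we may assume to contain $[0,\ell]\times[0,w_0]$. Along such a sequence $D(E,\cdot\cap Q_w)$ converges boundedly. So we may assume that $\Omega$ itself is such a finite union.

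The components of $\Omega\cap Q_w$ are then Jordan polygons, and $D$ is additive and non-negative on them. We keep only the component $G_w$ which contains $(0,\ell)\times(w,w_0)$. Its boundary consists of the left, lower and right sides of this rectangle, followed by an arc which does not depend on $w$. Let $U_0$ be the transport along this arc and put $t=w_0-w$. The transport around $\partial G_w$, starting from $(0,w_0)$, is
$$
U(t)=U_0\,e^{itJ_2}e^{i\ell J_1}e^{-itJ_2}=U_1\,e^{it(J_2+X)}e^{-itJ_2},\qquad U_1:=U_0e^{i\ell J_1}.
$$
Here $J_2+X=e^{-i\ell J_1}J_2e^{i\ell J_1}$. By \eqref{eq:J},
$$
X=\frac E2\int_0^\ell P_0(u)\,du,\qquad P_0(u):=e^{-iuJ_1}P_0e^{iuJ_1},
$$
so $X$ is non-negative and of trace class. All we shall use about $U_1$ is that it is unitary and independent of $t$.

\medskip
\emph{Step 2. The operator $X$.}
Conjugating the second identity in \eqref{eq:J} by $e^{i\ell J_1}$, we find for $M:=J_2+X/2$ that
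$$
MX+XM=(J_2+X)^2-J_2^2=\tfrac E2\big(P_0-P_0(\ell)\big).
$$
In an eigenbasis of $X$, with eigenvalues $x_j\geq0$, the entries of $MX+XM$ are $(x_j+x_k)M_{jk}$ and those of $[J_2,X]=[M,X]$ are $(x_k-x_j)M_{jk}$. Hence $\|[J_2,X]\|_2\leq E$, uniformly in $\ell$. Duhamel's formula now shows that $U^\sharp(t):=U_1e^{itX}$ satisfies $\|U(t)-U^\sharp(t)\|_2\leq Et^2/2$. Expanding $q$ in a Fourier series, we get
\begin{equation}\label{eq:duhamel}
\|q(U(t))-q(U^\sharp(t))\|_2\leq C_qEw_0^2\qquad(0\leq t\leq w_0).
\end{equation}

Next, the spectral measure of $J_1$ in the state $\e_0$ is $\frac2{\pi E}(E-\eta^2)_+^{1/2}d\eta$. So $X$ has the same non-zero eigenvalues as the operator on $L^2(0,\ell)$ with kernel
$$
\frac E2\langle\e_0,e^{i(u-u')J_1}\e_0\rangle=\frac1{2\pi}\int a(\eta)e^{i(u-u')\eta}\,d\eta,\qquad a(\eta):=2(E-\eta^2)_+^{1/2}.
$$
Let $\Pi$ be the spectral projection of $X$ for $[\delta,\infty)$, and let $n$ be its rank. By Szeg\H o's theorem for truncated convolution operators \cite{GS}, $n/\ell\to(2\pi)^{-1}|\{a\geq\delta\}|$. That is,
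\begin{equation}\label{eq:szego}
\lim_{\ell\to\infty}\frac n\ell=\frac1\pi\big(E-\delta^2/4\big)_+^{1/2}.
\end{equation}

\medskip
\emph{Step 3. Averaging.}
We write $q(z)^2=\sum_m\alpha_mz^m$. Then
$$
\|q(U^\sharp(t))\Pi\|_2^2=\alpha_0n+2\,\Re\sum_{m\geq1}\alpha_m\psi_m(t),\qquad\psi_m(t):=\Tr\big[\Pi\,(U_1e^{itX})^m\,\Pi\big].
$$
The functions $\psi_m$ are entire. For $\Im t\geq0$ we have $\|e^{itX}\|\leq1$ and $\|e^{itX}\Pi\|\leq e^{-\delta\,\Im t}$, so $|\psi_m(t)|\leq ne^{-\delta\,\Im t}$. Cauchy's theorem on the half-strip above $[0,w_0]$ gives $|\int_0^{w_0}\psi_m\,dt|\leq2n/\delta$.

Since $|q|\leq1$, we have $\|q(U^\sharp)\Pi\|_2\leq\sqrt n$. Therefore \eqref{eq:hol} and \eqref{eq:duhamel} yield
$$
D(E,G_w)\geq\|q(U(t))\Pi\|_2^2\geq\|q(U^\sharp(t))\Pi\|_2^2-C_qEw_0^2\sqrt n .
$$
After averaging over $w$ we arrive at
$$
\frac1{w_0}\int_0^{w_0}D(E,\Omega\cap Q_w)\,dw\geq\Big[\Big(\alpha_0-\frac{C_q}{\delta w_0}\Big)n-C_qEw_0^2\sqrt n\,\Big]_+ .
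$$
The right side does not depend on $\Omega$ or $b$. We multiply by $g(E)/\ell$ and integrate over $E$. By \eqref{eq:szego} and Fatou's lemma, the lower limit of the resulting bound as $\ell\to\infty$ is at least
$$
\Big(\alpha_0-\frac{C_q}{\delta w_0}\Big)\frac1\pi\int_0^\infty g(E)\big(E-\delta^2/4\big)_+^{1/2}dE .
$$
Condition \eqref{eq:q} allows the mean value $\alpha_0$ of $q^2$ to be as close to $1/2$ as we wish. Choosing first $q$ and $\delta$ and then $w_0$, we can make the last expression larger than $2C_1(f)-\epsilon$.
\end{proof}

\section{Local bounds near an arbitrary boundary}\label{sec:rough}

\begin{proposition}\label{local}
Given $\epsilon>0$, there is an $R_0$ such that for all $R\geq R_0$ and all $\Omega\in\OO_{R^2}$,
\begin{equation}\label{eq:local}
\int\rho(x/R)\,s_\Omega(x)\,dx\geq\frac{C_1(f)}R\Big|\int_\Omega(\nabla\rho)(x/R)\,dx\Big|-\epsilon\int_{Z_\Omega}\langle x/R\rangle^{-3}dx .
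\end{equation}
\end{proposition}

Applying this to all translates of $\Omega$ and integrating over the translation, we obtain the following consequence.

\begin{corollary}\label{localcor}
Given $\epsilon>0$, there is an $R_0$ such that for all $R\geq R_0$ and all $\Omega\in\OO_{R^2}$,
$$
\E_f(\Omega)\geq C_1(f)\Per_R(\Omega)-\epsilon\,|Z_\Omega| .
$$
\end{corollary}

Besides the differentiation theorems for Radon measures, the proof of the proposition uses the following facts from geometric measure theory \cite{AFP,Fa}.
\begin{enumerate}
\item[(G1)] If $\nu$ is a Radon measure and $\limsup_{r\to0}\nu(\D(y,r))/(2r)\geq c$ at each point $y$ of a Borel set $\Gamma$, then $\nu\geq c\,\HH|_\Gamma$.
\item[(G2)] A continuum of finite length is rectifiable. If $\Gamma$ is countably rectifiable and $\sigma=\HH|_\Gamma$ is locally finite, then for $\sigma$-a.e.\ $y$ the measures $r^{-1}\sigma(y+r\,\cdot)$ converge weakly, as $r\to0$, to the length measure on a line.
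\item[(G3)] If $F$ has locally finite perimeter, then $|\nabla1_F|=\HH|_{\partial^*F}$, and $F$ has density $1/2$ at each point of its reduced boundary $\partial^*F$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{local}]
Suppose that \eqref{eq:local} fails for some $R_n\to\infty$ and $\Omega_n\in\OO_{R_n^2}$. We put $m_n:=\int_{Z_{\Omega_n}}\langle x/R_n\rangle^{-3}dx$.

\medskip
\emph{Step 1. The size of $m_n$.}
We omit the index $n$ in this step. If $d(0)\geq2R$, then the first term on the right side of \eqref{eq:local} vanishes and the left side is $O(R^2d(0)^{-10})$. On the other hand $m\geq c(R/d(0))^3$ by Lemma \ref{layer}(i). So \eqref{eq:local} would hold for large $R$, and we may assume that $d(0)<2R$.

The failure of \eqref{eq:local} and Proposition \ref{crude} give $\epsilon m<CR^{-1}|\Omega\cap\D(0,R)|$. In particular $m\leq CR/\epsilon$. Let $t\leq3R$ be the larger of $1$ and $\sup_{\D(0,R)}d$. By Lemma \ref{layer}(iii), $|\Omega\cap\D(0,R)|\leq Ctm$, and therefore $t\geq c\epsilon R$. Lemma \ref{layer}(ii) then gives $m\geq ct$. We have shown that, for large $n$,
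\begin{equation}\label{eq:mass}
c\,\epsilon\leq m_n/R_n\leq C/\epsilon .
\end{equation}

\medskip
\emph{Step 2. The limit objects.}
Let $\Omega_n'=R_n^{-1}\Omega_n$. Let $\nu_n$ and $\mu_n$ be the images of the measures $R_n^{-1}1_{Z_{\Omega_n}}dx$ and $R_n^{-1}s_{\Omega_n}dx$ under $x\mapsto x/R_n$. By \eqref{eq:mass}, $\int\langle x\rangle^{-3}d\nu_n$ is bounded. Lemma \ref{layer}(i) shows that
$$
|s_{\Omega_n}|\leq C\big(1_{Z_{\Omega_n}}+1_{Z_{\Omega_n}}*\omega(|\cdot|)\big).
$$
After passing to a subsequence, $\nu_n$, $\mu_n$ and $|\mu_n|$ therefore converge weakly on compact sets. We call the first two limits $\nu$ and $\mu$. The third is at most $C\nu$, so $|\mu|\leq C\nu$.

We may also assume that $\dist(\cdot,\R^2\setminus\Omega_n')\to\dist(\cdot,Y)$ locally uniformly, for a non-empty closed set $Y$. The measure $\nu$ is supported in $Y$. The components of $\R^2\setminus\Omega_n'$ have diameter at least $R_n$. Taking Hausdorff limits of continua, we see that
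\begin{equation}\label{eq:continua}
\text{for all $y\in Y$ and $r>0$, a continuum in $Y\cap\overline{\D(y,r)}$ joins $y$ to $\partial\D(y,r)$.}
\end{equation}

Let $F:=\R^2\setminus Y$. Every compact subset of $F$ lies in $\Omega_n'$ for large $n$. If $V\subset Y$ is compact, then $d=o(R_n)$ on $R_nV$, and Lemma \ref{layer}(iii) with \eqref{eq:mass} gives $|\Omega_n'\cap V|\to0$. Hence $1_{\Omega_n'}\to1_F$ in $L^1_{\rm loc}$. Dividing the negation of \eqref{eq:local} by $R_n$ and using \eqref{eq:mass}, we obtain
$$
\int\rho\,d\mu\leq C_1(f)\Big|\int_F\nabla\rho\,dx\Big|-c\,\epsilon^2 .
$$
We shall reach a contradiction by proving that $F$ has locally finite perimeter and that
\begin{equation}\label{eq:goal}
\mu\geq C_1(f)\,|\nabla1_F| .
\end{equation}
For later use, let $\chi_{y,r}(x)=\min\{1,(2-|x-y|/r)_+\}$. Proposition \ref{crude} gives in the limit
\begin{equation}\label{eq:crudelimit}
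\int\chi_{y,r}\,d\mu\geq-Cr^{-1}|F\cap\D(y,2r)| .
\end{equation}

\medskip
\emph{Step 3. The limit boundary.}
Let $F^j$ be the components of $F$. We put $\Gamma:=\bigcup_j\partial F^j$ and $\sigma:=\HH|_\Gamma$. Every connected set which meets both $F$ and $Y$ meets $\Gamma$.

Let $y\in\partial F^j$ and let $r$ be small. Then $F^j$ contains a path from $\D(y,r/4)$ to the exterior of $\D(y,r)$. For large $n$, a component of $\R^2\setminus\Omega_n'$ also joins these two sets. As in the proof of Lemma \ref{layer}(ii), every circle around $R_ny$ of integer radius between $R_nr/4$ and $R_nr$ then contains a point with $d=1/2$. Thus $\nu(\overline{\D(y,r)})\geq cr$. By (G1) we have $\sigma\leq C\nu$, so $\sigma$ is locally finite.

By \eqref{eq:continua}, $Y\cup\{\infty\}$ is connected. Hence each $F^j$ is simply connected and has connected boundary in the Riemann sphere. It follows that $\partial F^j$ is a countable union of continua of finite length, and $\Gamma$ is countably rectifiable by (G2).

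On any line, $1_F$ is locally constant away from $\Gamma$. For an open set $V$, the number of points of $\Gamma\cap V$ on a horizontal line, integrated over all such lines, is at most $\sigma(V)$. The same holds for vertical lines. Therefore $|\nabla1_F|\leq2\sigma$. In particular $F$ has locally finite perimeter, and $\partial^*F\subset\Gamma$ up to an $\HH$-null set.

\medskip
\emph{Step 4. The singular part of $\mu$.}
Let $y\in Y$. By \eqref{eq:continua}, every circle around $y$ which meets $F$ also meets $\Gamma$. The radii $t<r$ of such circles form a set of measure at most $\sigma(\D(y,r))$. Hence $|F\cap\D(y,r)|\leq2\pi r\,\sigma(\D(y,r))$, and \eqref{eq:crudelimit} gives
\begin{equation}\label{eq:sing}
\int\chi_{y,r}\,d\mu\geq-C\sigma(\D(y,2r)).
\end{equation}

We write $\mu=\phi\,\nu$, and let $\nu^s$ be the singular part of $\nu$ with respect to $\sigma$. Then $\nu^s$-a.e.\ point $y$ has the following three properties. It is a Lebesgue point of $\phi$ with respect to $\nu$. It satisfies $\sigma(\D(y,r))=o(\nu(\D(y,r)))$. And there are arbitrarily small $r$ with $\nu(\D(y,2r))\leq8\nu(\D(y,r))$, since otherwise $\nu(\D(y,r))=O(r^3)$, which happens only on a $\nu$-null set. Along these radii \eqref{eq:sing} gives $\phi(y)\geq0$. Consequently
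$$
\mu\geq\theta\,\sigma,\qquad\theta:=d\mu/d\sigma .
$$

\medskip
\emph{Step 5. Thin rectangles.}
In any orthonormal coordinates, let $Q(b)=(-r,r)\times(-a,b)$ with $0<a<r$ and $a\leq b\leq2a$. Assume that the lines $x_1=\pm r$ are $\nu$-null and that $[-r,r]\times\{-a\}\subset F$. We claim that
\begin{equation}\label{eq:one}
\frac1a\int_a^{2a}\mu(Q(b))\,db\geq2r\,C_1(f)-Ca-\frac Ca\,\big|F\cap\big((-r,r)\times(a,2a)\big)\big| .
\end{equation}
If in addition $[-r,r]\times\{a\}\subset F$, we claim that
\begin{equation}\label{eq:two}
\mu(Q(a))\geq-Ca .
\end{equation}

Choose $\delta\in(0,a/2)$ such that the $3\delta$-neighborhood of $[-r,r]\times\{-a\}$ lies in $\Omega_n'$ for large $n$. Fix $\epsilon'>0$ and take the corresponding $w_0$ from Proposition \ref{wall}. For $0\leq w\leq w_0$ let
$$
G=\Omega_n\cap R_nQ(b)\cap\{x_2>-R_na+w\}.
$$
For $x\in G$, let $t_1$, $t_2$ and $t_3$ be the distances from $x$ to the bottom, the top and the vertical sides of the rectangle used in this cut.

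If $t_1\leq\delta R_n$, then $G$ coincides with a half-plane in $\D(x,\min\{t_3,\delta R_n\})$, and $\D(x,\delta R_n)\subset\Omega_n$. If $t_1>\delta R_n$, then $G$ coincides with $\Omega_n$ in $\D(x,\min\{t_2,t_3,\delta R_n\})$. In both cases \eqref{eq:locality} gives
$$
|s_G(x)-s_{\Omega_n}(x)-s_+(t_1)|\leq C\big(\omega(\delta R_n)+\omega(t_2)+\omega(t_3)\big).
$$
We integrate over $G$ and use \eqref{eq:halfplane}. Since $s_{\Omega_n}$ is negligible in the strip of height $w$ which was removed, we find, uniformly in $w$ and $b$,
\begin{equation}\label{eq:cut}
R_n^{-1}\E_f(G)\leq\mu_n(Q(b))+2r\,C_1(f)+Ca+CR_n^{-1}\int_G\omega(t_2)\,dx+o(1).
\end{equation}

For large $n$, the intersection of $\Omega_n$ with $\D(0,4rR_n)$ belongs to $\OO_\infty$, so Proposition \ref{wall} applies to it with $\ell=2rR_n$. Thus the average over $w$ of the left side of \eqref{eq:cut} is at least $2r(2C_1(f)-\epsilon')$.

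We now average over $b$ as well and let $n\to\infty$. For all but countably many $b$ we have $\nu(\partial Q(b))=0$, so $\mu_n(Q(b))\to\mu(Q(b))$ boundedly. By Fubini's theorem, the average of the term with $\omega(t_2)$ is bounded in the limit by $Ca^{-1}|F\cap((-r,r)\times(a,2a))|$. Letting $\epsilon'\to0$ proves \eqref{eq:one}.

For \eqref{eq:two} we take $b=a$, so that $\nu(\partial Q(a))=0$, and treat the top in the same way as the bottom. The term with $\omega(t_2)$ in \eqref{eq:cut} is then replaced by a second copy of $2r\,C_1(f)$.

\medskip
\emph{Step 6. The density $\theta$.}
For $\sigma$-a.e.\ $y$, the convergence in (G2) holds and $|\mu-\theta(y)\sigma|(\D(y,r))=o(r)$. We fix such a point and choose coordinates in which $y=0$ and the tangent line is the $x_1$-axis. Let $\eta>0$ be small and put $a=\eta r$. Then, as $r\to0$,
$$
\mu(Q(b))=2r\,\theta(y)+o(r)\quad\text{uniformly in }b\in[a,2a],\qquad\int\chi_{y,r/2}\,d\mu=\tfrac32r\,\theta(y)+o(r).
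$$
Consider the rectangles
$$
\Lambda_\pm=\{|x_1|<2r,\ \eta r/2<\pm x_2<2r\},\qquad\Lambda_\pm'=\{|x_1|\leq r,\ \eta r\leq\pm x_2\leq r\}.
$$
We have $\sigma(\Lambda_\pm)=o(r)$. We claim that, for small $r$, each side is either \emph{full}, meaning that $\Lambda_\pm'\subset F$, or \emph{empty}, meaning that $|F\cap\Lambda_\pm|\leq4r\,\sigma(\Lambda_\pm)=o(r^2)$.

Indeed, suppose that $\Lambda_+'$ meets $Y$. By \eqref{eq:continua}, $Y\cap\Lambda_+$ contains a continuum whose projection to one of the axes has length at least $\eta r/8>\sigma(\Lambda_+)$. So some horizontal or vertical segment across $\Lambda_+$ meets $Y$ and misses $\Gamma$. This segment lies in $Y$. Every perpendicular segment across $\Lambda_+$ meets it, and therefore lies in $Y$ unless it meets $\Gamma$. Those which meet $\Gamma$ cover an area of at most $4r\,\sigma(\Lambda_+)$. The same argument applies to $\Lambda_-$, and the claim follows.

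We let $r\to0$ along a sequence for which the lines $x_1=\pm r$ are $\nu$-null and the type of each side is fixed. There are three cases.
\begin{itemize}
\item Both sides are empty. Then $|F\cap\D(y,r)|\leq2\eta r^2+o(r^2)$, and \eqref{eq:crudelimit} gives $\theta(y)\geq-C\eta$.
\item Both sides are full. Then \eqref{eq:two} gives $\theta(y)\geq-C\eta$.
\item One side is full and the other is empty. Then \eqref{eq:one} gives $\theta(y)\geq C_1(f)-C\eta$.
\end{itemize}
Since $\eta$ is arbitrary, $\theta\geq0$ almost everywhere. If $y\in\partial^*F$, then $F$ has density $1/2$ at $y$, which rules out the first two cases for small $\eta$. Hence $\theta\geq C_1(f)$ almost everywhere on $\partial^*F$. Together with (G3) and Steps 3 and 4, this proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Control of the boundary layer}

The error in Corollary \ref{localcor} will be absorbed by the deficit at low energies. To this end we retain a term which is discarded in Berezin's argument \cite{Be}.

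\begin{lemma}\label{coercive}
There is an $E_*>0$ such that for all $0<E\leq E_*$ and all $\Omega\in\OO_{1/E}$,
$$
\int_0^ED(E',\Omega)\,dE'\geq\frac{E^2}{32\pi}\,|Z_\Omega| .
$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $H_\Omega$ below $E$, extended by zero to $L^2(\R^2)$, and let $\Phi=(E+\Delta)_+^{1/2}$ on $L^2(\R^2)$. For every measurable set $V$ we have $\|1_V\Phi\|_2^2=E^2|V|/(8\pi)$. Since $\Phi^2\geq E+\Delta$, we also have $\|\Pi\Phi\|_2^2\geq\Tr(E-H_\Omega)_+$. Hence
$$
\int_0^ED(E',\Omega)\,dE'=\|1_\Omega\Phi\|_2^2-\Tr(E-H_\Omega)_+\geq\|(1_\Omega-\Pi)\Phi\|_2^2\geq\big(\|1_{Z_\Omega}\Phi\|_2-\|1_{Z_\Omega}\Pi\Phi\|_2\big)^2 .
$$
Moreover $\|1_{Z_\Omega}\Pi\Phi\|_2^2\leq E\int_{Z_\Omega}\Pi(x,x)\,dx$. So it suffices to show that $\Pi(x,x)\leq E/(32\pi)$ on $Z_\Omega$.

Let $p_t$ be the Dirichlet heat kernel of $\Omega$. Then
$$
\Pi(x,x)\leq e^2\int p_{1/E}(x,y)^2\,dy\leq\frac{e^2E}{4\pi}\int p_{1/E}(x,y)\,dy .
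$$
The last integral is the probability that Brownian motion started at $x$ stays in $\Omega$ up to time $1/E$. With probability tending to one as $E\to0$, its path up to that time stays in $\D(x,1/(4E))$ and separates $\D(x,1)$ from infinity. If $x\in Z_\Omega$, then $\D(x,1)$ meets a component of $\R^2\setminus\Omega$ of diameter at least $1/E$, and every such path hits this component. So the integral tends to zero uniformly in $\Omega$ and $x\in Z_\Omega$.
\end{proof}

\subsection{Completing the proof}

Let $f$ be admissible. We write $f_i(E)=\int_E^\infty g_i$ for the functions $g_i$ chosen below.

Since $g$ is bounded below near zero, there are $E_0\leq E_*$ and a smooth non-increasing function $g_0\leq g$ which equals a positive constant on $[0,E_0/2]$, vanishes on $[E_0,\infty)$, and satisfies $C_1(f_0)\leq\frac\epsilon2C_1(f)$. An integration by parts in \eqref{eq:deficit} and Lemma \ref{coercive} give a constant $c_0>0$ such that
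$$
\E_{f_0}(\Omega)\geq2c_0|Z_\Omega|\qquad\text{for all }\Omega\in\OO_{2/E_0}.
$$

If $f$ is a Schwartz function, we put $g_1=g-g_0$. Then $\E_f=\E_{f_0}+\E_{f_1}$. Otherwise we use the lower semicontinuity of $g-g_0$ to choose $g_1\in C_c^\infty(0,\infty)$ with $0\leq g_1\leq g-g_0$ and $C_1(f_1)\geq(1-\epsilon)C_1(f)$. Then $\E_f\geq\E_{f_0}+\E_{f_1}$ on $\OO_\infty$, by \eqref{eq:polya}.

In both cases $f_1$ is a non-increasing Schwartz function with $C_1(f_1)\geq(1-\epsilon)C_1(f)$. We apply Corollary \ref{localcor} to $f_1$, with $c_0$ in place of $\epsilon$. For every sufficiently large $R$ we obtain
\begin{equation}\label{eq:final}
\E_f(\Omega)\geq(1-\epsilon)\,C_1(f)\Per_R(\Omega)+c_0|Z_\Omega| .
\end{equation}
This holds for all $\Omega\in\OO_\infty$, and for all $\Omega\in\OO_{R^2}$ if $f$ is a Schwartz function. Since $\Per_R(\Omega/h)=h^{-1}\Per_{Rh}(\Omega)$, the theorem follows by applying \eqref{eq:final} to $\Omega/h$.
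\qed

\section{Proof of Corollary \ref{shape}}\label{sec:shape}

For the disc $\D$ of area one, the two-term Weyl law $D(E,\D)=\sqrt E/(2\sqrt\pi)+o(\sqrt E)$ holds as $E\to\infty$ \cite{KF}. By \eqref{eq:deficit} and dominated convergence, $h\,\E_f(\D/h)\to2\sqrt\pi\,C_1(f)$. This gives the lower bound in \eqref{eq:shape}.

It remains to consider competitors $\Omega_h$ with
\begin{equation}\label{eq:good}
\limsup_{h\to0}h\,\E_f(\Omega_h/h)\leq2\sqrt\pi\,C_1(f).
\end{equation}
We fix a small $\epsilon$ and take $R$ as in \eqref{eq:final}, which applies to $\Omega_h/h$ for small $h$. It shows that $|Z_{\Omega_h/h}|=O(h^{-1})$. For $v_h:=1_{\Omega_h}*\rho_{Rh}$, Lemma \ref{layer}(iii) then gives
$$
\|v_h-1_{\Omega_h}\|_{L^1}=2\int_{\Omega_h}(1-v_h)\,dx\leq CRh^2|Z_{\Omega_h/h}|=O(h).
$$
By the coarea formula there is a level $t_h\in(\epsilon,1-\epsilon)$ such that $F_h:=\{v_h>t_h\}$ satisfies $(1-2\epsilon)\Per(F_h)\leq\Per_{Rh}(\Omega_h)$. Also $|F_h\triangle\Omega_h|\leq\epsilon^{-1}\|v_h-1_{\Omega_h}\|_{L^1}\to0$. Using \eqref{eq:final} once more, we find
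$$
h\,\E_f(\Omega_h/h)\geq(1-3\epsilon)\,C_1(f)\Per(F_h).
$$

The isoperimetric inequality gives $\Per(F_h)\geq2\sqrt\pi-o(1)$. As $\epsilon$ is arbitrary, \eqref{eq:shape} follows. Finally, the quantitative isoperimetric inequality \cite{FMP} states that for any set $F$ of finite positive area there is a disc $\D'$ of the same area with
$$
\Big(\frac{|F\triangle\D'|}{|F|}\Big)^2\leq C\Big(\frac{\Per(F)}{2\sqrt{\pi|F|}}-1\Big).
$$
By \eqref{eq:good}, the right side for $F=F_h$ is at most $C\epsilon+o(1)$. So $\Omega_h$ differs from a disc of area one by a set of area at most $C\sqrt\epsilon+o(1)$, for every small $\epsilon$.
\qed

\appendix

\section{Eigenvalue counting and the boundary transport}\label{app:index}

Inequality \eqref{eq:hol} is a close relative of the counting estimate of \cite{TW}, where the transport and the commutator in \eqref{eq:J} are used to prove \eqref{eq:polya}. We give a self-contained proof, based on a finite-dimensional magnetic version of the transport and on a boundary condition of Atiyah--Patodi--Singer type \cite{APS}. Such conditions were used to count magnetic eigenvalues in \cite{FFGKP}.

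\subsection{The magnetic operator}

Let $\Omega$ be a smoothly bounded Jordan domain, and let $\A\in C^\infty(\overline\Omega,\R^2)$ satisfy $B=\curl\A\geq B_0>0$. On $\C^K$, with basis $\e_0,\ldots,\e_{K-1}$, we define
$$
S_K\e_j=c_j\e_{j+1},\qquad c_j=\sqrt{2B_0(K-1-j)},\qquad\mathcal A=(A_1+\Re S_K,\ A_2-\Im S_K).
$$
Let $U_K$ be the transport around $\partial\Omega$, in the positive sense, for the equation $W'=i\,\dot\gamma\cdot\mathcal A(\gamma)\,W$. We write its eigenvalues as $e^{2\pi i\vartheta_j}$ with $0<\vartheta_j\leq1$, $j=0,\ldots,K-1$.

\begin{proposition}\label{index}
The number of Dirichlet eigenvalues of $(-i\nabla-\A)^2$ below $(2K+1)B_0$ is at most
$$
m:=\frac K{2\pi}\int_\Omega B\,dx-\sum_j\vartheta_j .
$$
\end{proposition}

\begin{proof}
Since $\Tr S_K=0$, we have $\det U_K=\exp(iK\int_\Omega B)$. So $m$ is an integer.

\medskip
\emph{Step 1. An integration by parts.}
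We put $\pi_j=-i\partial_j-\mathcal A_j$ and $a=(-i\partial_1-A_1)+i(-i\partial_2-A_2)$, with formal adjoint $a^\dagger$. Let
$$
\mathcal D=\pi_1-i\pi_2=a^\dagger-S_K,\qquad\mathcal D^\dagger=\pi_1+i\pi_2=a-S_K^* .
$$
Our choice of $c_j$ gives
$$
\mathcal F:=-i[\pi_1,\pi_2]=B+\tfrac12[S_K^*,S_K]=(B-B_0)+KB_0P_0\geq KB_0P_0 .
$$
For $V=(v_0,\ldots,v_{K-1})\in H^1(\Omega,\C^K)$, Green's formula yields
\begin{equation}\label{eq:weitz}
\|\mathcal DV\|^2=\|\mathcal D^\dagger V\|^2+2\langle V,\mathcal FV\rangle+2\beta(V),\qquad\beta(V):=\int_0^{2\pi}\Big\langle V,\Big(-i\frac d{ds}-\dot\gamma\cdot\mathcal A\Big)V\Big\rangle\,ds .
\end{equation}
Here $\gamma:[0,2\pi]\to\partial\Omega$ is any smooth positive parametrization, and $\beta$ is a continuous form on $H^{1/2}$. We take $\gamma(s)=\varphi(e^{is})$, where $\varphi$ is a Riemann map from the unit disc onto $\Omega$. It is a diffeomorphism up to the boundary.

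\medskip
\emph{Step 2. A boundary condition.}
Let $\theta_0=\vartheta_0+m$ and $\theta_j=\vartheta_j$ for $j\geq1$. Let $\Theta$ be the Hermitian matrix with these eigenvalues in an orthonormal eigenbasis of $U_K$. Then $G(s)=W(s)e^{-is\Theta}$ is a smooth loop of unitary matrices. Its determinant has winding number zero, by the definition of $m$. The loop is therefore contractible in the unitary group, and it extends to a smooth unitary function $G$ on $\overline\Omega$.

We write $V=G\tilde V$. Let $\tilde v_{j,n}$ be the $n$-th Fourier coefficient, in the variable $s$, of the $j$-th component of $\tilde V|_{\partial\Omega}$ in the eigenbasis. Then
$$
\beta(V)=2\pi\sum_{j,n}(n-\theta_j)\,|\tilde v_{j,n}|^2 .
$$
Let $\mathcal V\subset H^1(\Omega,\C^K)$ be the closed subspace defined by $\tilde v_{j,n}=0$ for $n<\lceil\theta_j\rceil$. On $\mathcal V$ we have $\beta\geq0$.

\medskip
\emph{Step 3. The index.}
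On the unit disc, $\partial_z$ maps $H^1$ onto $L^2$. Its kernel consists of the antiholomorphic functions, whose traces are exactly the $H^{1/2}$ functions with Fourier modes $n\leq0$. Hence $\partial_z$ is bijective on the functions whose traces have only modes $n\geq1$. On those with only modes $n\geq n_0$ it is Fredholm of index $1-n_0$.

After conjugation by $G$ and composition with $\varphi$, the operator $\mathcal D$ becomes $-2i(\varphi')^{-1}\partial_z$ plus a bounded multiplication operator. The latter is compact from $H^1$ to $L^2$. So $\mathcal D:\mathcal V\to L^2$ is Fredholm of index $\sum_j(1-\lceil\theta_j\rceil)=-m$.

It is also injective. Indeed, if $\mathcal DV=0$, then \eqref{eq:weitz} gives $v_0=0$ and $\mathcal D^\dagger V=0$. The second equation reads $av_j=c_jv_{j+1}$, so all components vanish. Thus $\mathcal D\mathcal V$ has codimension $m$.

\medskip
\emph{Step 4. Conclusion.}
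The functions $u\in H_0^1(\Omega)$ with $u\,\e_0\in\mathcal D\mathcal V$ form a subspace of codimension at most $m$. If $\mathcal DV=u\,\e_0$ with $V\in\mathcal V$, then $u=a^\dagger v_0$, and $\|u\|^2\geq2KB_0\|v_0\|^2$ by \eqref{eq:weitz}. Consequently
$$
\|u\|^2=\langle au,v_0\rangle\leq(2KB_0)^{-1/2}\|au\|\,\|u\| .
$$
On this subspace we therefore have
$$
\|(-i\nabla-\A)u\|^2=\|au\|^2+\int_\Omega B|u|^2dx\geq(2K+1)B_0\|u\|^2 ,
$$
and the variational principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{magnetic}]
Replacing $\A$ by $\A/h$, we may take $h=1$. Every compact subset of $\Omega$ lies in a finite disjoint union of smoothly bounded Jordan domains which are relatively compact in $\Omega$. Since $C_c^\infty(\Omega)$ is a form core, the theorem follows from Proposition \ref{index} and the variational principle.
\end{proof}

\subsection{The limit of vanishing field}

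\begin{corollary}\label{holonomy}
Inequality \eqref{eq:hol} holds for every Jordan polygon, and \eqref{eq:polya} holds for every $\Omega\in\OO_\infty$.
\end{corollary}

\begin{proof}
First let $G$ be a smoothly bounded Jordan domain. We take $B_0=E/(2K)$ and $\A=\frac{B_0}2(-x_2,x_1)$, and let $K\to\infty$. Then $\A\to0$ uniformly on $G$. So for large $K$ the magnetic operator has at least $N(E,G)$ eigenvalues below $E<(2K+1)B_0$. Proposition \ref{index} and \eqref{eq:q} give
$$
D(E,G)\geq\sum_j\vartheta_j\geq\sum_{j<K}\|q(U_K)\e_j\|^2 .
$$
We extend $S_K$ by zero to $\ell^2$. Then $S_K\to\sqrt E\,S$ and $S_K^*\to\sqrt E\,S^*$ strongly, with uniformly bounded norms. By the Dyson series $U_K\to U$ strongly, and hence $q(U_K)\to q(U)$ strongly. Fatou's lemma gives \eqref{eq:hol}.

For a polygon we round off the corners. The transports converge in norm, the areas converge, and $N(E,\cdot)$ is lower semicontinuous. So \eqref{eq:hol} persists, again by Fatou's lemma. Finally, \eqref{eq:polya} follows by exhaustion, as in the proof of Theorem \ref{magnetic}.
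\end{proof}

\section{A uniform estimate on integral kernels}\label{app:kernel}

The following consequence of finite propagation speed is standard; compare \cite{CGT}. All kernels that occur are continuous in the interior of the domain, by elliptic regularity.

\begin{lemma}\label{kernel}
Let $f$ be a Schwartz function on $[0,\infty)$. There is a constant $C$ such that for all $t>0$, all open sets $\Omega,\Omega'\subset\R^2$ and all $x\in\Omega$ with $\Omega\cap\D(x,t)=\Omega'\cap\D(x,t)$,
$$
|f(H_\Omega)(x,x)-f(H_{\Omega'})(x,x)|\leq C\omega(t).
$$
\end{lemma}

\begin{proof}
The Dirichlet heat kernel is bounded by the free one, so $(1+H_\Omega)^{-2}(x,x)\leq1/(4\pi)$. Hence, for any real even Schwartz function $\psi$,
\begin{equation}\label{eq:diag}
|\psi(\sqrt{H_\Omega})(x,x)|\leq\frac1{4\pi}\sup_k\,(1+k^2)^2|\psi(k)| .
\end{equation}
We may assume that $f$ is real. Then \eqref{eq:diag} settles the case $t\leq1$.

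For $t>1$ we cut off the Fourier transform of $k\mapsto f(k^2)$ smoothly and write $f(k^2)=\psi_1(k)+\psi_2(k)$. Here $\psi_1$ and $\psi_2$ are even, $\hat\psi_1$ is supported in $[-t/2,t/2]$, and $(1+k^2)^2|\psi_2(k)|\leq C\omega(t)$. The contribution of $\psi_2$ is bounded by \eqref{eq:diag}.

The wave equation for the Dirichlet Laplacian on any open set has propagation speed at most one \cite{Si}. So for $u\in C_c^\infty(\Omega\cap\D(x,t/4))$ and $|\tau|\leq t/2$, the function $\cos(\tau\sqrt{H_\Omega})u$ is supported in $\overline{\D(x,3t/4)}$. By uniqueness it equals $\cos(\tau\sqrt{H_{\Omega'}})u$. Therefore the kernels of $\psi_1(\sqrt{H_\Omega})$ and $\psi_1(\sqrt{H_{\Omega'}})$ agree near $(x,x)$.
\end{proof}

\end{document}
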